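\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\fu}{\mathfrak u}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\mt}{\mathrm{mt}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ext}{Ext}
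\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Frob}{Frob}

\title[Ramanujan congruences and mixed Tate motives]
{Ramanujan congruences and mixed Tate motives\\ of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ell$ be an odd regular prime. We prove that, for every $N$, the mixed Tate motives over $\Z[1/N]$ cut out the maximal pro-$\ell$ extension of $\Q(\mu_\ell)$ unramified outside $N\ell$. It follows that a newform of level $N$ satisfies a congruence of Ramanujan type at $\ell$ exactly when its Galois representation comes from such motives modulo all powers of $\ell$. For irregular $\ell$ we reduce the statement to level one. The proof rests on showing that a Frobenius element commutes only with its own decomposition group, which we deduce from point counts on covers of configuration spaces and from the Carlitz--McConnel theorem.
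\end{abstract}
\maketitle

\section{Introduction}

Let $f=\sum a_nq^n$ be a newform of weight $k\ge2$, and let $\lambda$ be a prime of its coefficient field lying above an odd prime $\ell$. We say that $f$ satisfies a \emph{Ramanujan congruence} modulo $\lambda$ if there are integers $i,j$ such that
\begin{equation}\label{e0}
a_v\equiv v^i+v^j \pmod\lambda
\end{equation}
for all but finitely many primes $v$. The prototype is $\tau(v)\equiv1+v^{11}\pmod{691}$, where the modulus comes from a Bernoulli number.

In higher level the primes dividing the level are a second source of such congruences. At prime level $p$ they were found by Mazur \cite{Mz} in weight two, for $\ell\ge 5$ dividing $p-1$. Billerey--Menares \cite{BM} and Dummigan--Fretwell \cite{DF} found them in higher weight, for large $\ell$ dividing $p^k-1$, and Gaba and Popa \cite{GP} determined the Atkin--Lehner sign of the newform. See \cite{Deo,LPW} for later existence and counting results. These congruences ``of local origin'' also occur modulo regular primes.

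The right side of \eqref{e0} is the trace of Frobenius on a sum of two Tate motives, and Harder's program \cite{Ha} relates Eisenstein congruences to extensions between such motives. It is natural to ask how much of $f$ is accounted for by mixed Tate motives with the same bad primes as $f$. In this paper we show that all of it is: the congruence \eqref{e0} extends to every power of $\ell$.

Let $\MT(N)$ be the category of mixed Tate motives over $\Z[1/N]$ of Deligne and Goncharov \cite{DG}. The $\ell$-adic realization $V_\ell$ of an object $V$ is a representation of $G_\Q=\Gal(\Qb/\Q)$ unramified outside $N\ell$. For a finite extension $E/\Q_\ell$, a \emph{matrix coefficient} of $V$ over $E$ is a function $g\mapsto\theta(gx)$ on $G_\Q$, with $x\in V_\ell\otimes E$ and $\theta$ a linear form. We take for $E$ the completion at $\lambda$ of the coefficient field of $f$. Let $T_f$ be a stable lattice in the $\lambda$-adic representation $\rho_f$, normalized so that an arithmetic Frobenius at $v$ has trace $a_v$.

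\begin{thm}\label{T1}
Let $\ell$ be an odd regular prime, let $N\ge1$, and let $f$ be a newform whose level is divisible only by primes dividing $N\ell$. The following are equivalent.

\emph{(i)} The form $f$ satisfies a Ramanujan congruence modulo $\lambda$.

\emph{(ii)} For every $n\ge1$ there is a matrix coefficient $c$ over $E$ of an object of $\MT(N)$ such that
\[ a_v\equiv c(\Frob_v)\pmod{\ell^n} \]
for all primes $v\nmid N\ell$ and all Frobenius elements $\Frob_v$ at $v$.

\emph{(iii)} For every $n\ge1$ the $\Z_\ell[G_\Q]$-module $T_f/\ell^nT_f$ is a subquotient of a stable lattice in $V_\ell$, for some object $V$ of $\MT(N)$.
\end{thm}

The motive necessarily depends on $n$, since $\rho_f$ is irreducible. The theorem is a consequence of the following analogue of the Kronecker--Weber theorem, which applies to Galois representations of any dimension.

Let $\Omega_N$ be the maximal pro-$\ell$ extension of $\Q(\mu_\ell)$ unramified outside $N\ell$, and set $G_N=\Gal(\Omega_N/\Q)$. Let $\Omega_N^\mt$ be the fixed field of the common kernel of the representations $V_\ell$, for $V$ in $\MT(N)$. It is easy to see that $\Omega_N^\mt\subset\Omega_N$.

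\begin{thm}\label{T2}
If $\ell$ is an odd regular prime, then
\[ \Omega_N^\mt=\Omega_N\qquad\text{for every }N\ge1. \]
For an arbitrary odd prime $\ell$, the equality for $N=1$ implies the equality for all $N$.
\end{thm}

We prove both theorems in Section~\ref{S3}. The closest earlier result is the case $N=1$. Ihara asked whether the Galois action on the pro-$\ell$ fundamental group of $\PP^1-\{0,1,\infty\}$ cuts out $\Omega_1$ (see \cite{Ih,AI}). For odd regular $\ell$, Sharifi \cite{Sh} deduced this from the Deligne--Ihara conjecture, which was later proved by Brown \cite{Br}. We use this result as the start of an induction on the primes dividing $N$. In Corollary~\ref{C1} we answer the analogue of Ihara's question for $\PP^1-\{0,\pm1,\infty\}$. For general $N$, Hain and Matsumoto \cite{HM} computed the proalgebraic group through which $G_\Q$ acts on mixed Tate representations. Theorem~\ref{T2} concerns the kernel of this action, which their computation does not determine.

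The difficulty in adding a prime $p$ to the level is a mismatch of sizes. The motivic Lie algebra acquires a single new generator, dual to the Kummer class of $p$. The Galois group acquires a new inertia group for each of the infinitely many primes above $p$ in the previous field. We show in Section~\ref{S2} that these inertia groups remain independent in the motivic Galois group, provided that the corresponding Frobenius elements are pairwise distinct.

This last property is our other main result. Let $\chi:G_N\to\Z_\ell^\times$ be the cyclotomic character.

\begin{thm}\label{T3}
Let $\ell$ be any odd prime, let $p\nmid N\ell$, and let $\vp\in G_N$ be a Frobenius element at $p$.

\emph{(i)} If $g\in G_N$ commutes with $\vp$, then $\chi(g)$ lies in the closure of $p^\Z$ in $\Z_\ell^\times$.

\emph{(ii)} If $\Omega_N^\mt=\Omega_N$, then the centralizer of $\vp$ in $G_N$ is the closed subgroup generated by $\vp$.
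\end{thm}

The proof is given in Section~\ref{S4}. For $q$ a power of $p$, color each pair of elements of $\FF_q$ by the class of their difference modulo $\ell^m$-th powers. The number of configurations with given colors is a trace of Frobenius on a representation of $G_N$. An element commuting with $\vp$ therefore permutes the colors while preserving all these numbers. By taking configurations of $q$ points, we see that it is induced by a permutation of $\FF_q$. A theorem of Carlitz \cite{Ca} and McConnel \cite{Mc}, in a form due to Lenstra \cite{Le}, shows that this permutation is semilinear.

We end the introduction by stating what is not proved here. We do not establish $\Omega_1^\mt=\Omega_1$ for irregular $\ell$. For such primes, including $691$, the conclusions of Theorems~\ref{T1} and~\ref{T2} are obtained only under that hypothesis, which by \cite{Br} is Ihara's question. Also, the argument gives no bound for the size of the motives in Theorem~\ref{T1} in terms of $n$.

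\section{Mixed Tate motives and their Galois representations}\label{S2}

In \S\ref{s2.1} we recall the structure of the motivic Galois group, and in \S\ref{s2.2} we split it by means of a Frobenius element. In \S\ref{s2.3} we approximate functions on $G_N$ by matrix coefficients. In \S\ref{s2.4} we give a criterion for conjugates of one generator to generate a free pro-$\ell$ group. Throughout, $\ell$ is any odd prime.

\subsection{The motivic Galois group}\label{s2.1}
We need the following facts from \cite[\S\S1--2]{DG}. The category $\MT(N)$ is Tannakian over $\Q$, and it contains $\MT(M)$ when $M\mid N$. Each realization $V_\ell$ has a functorial weight filtration, compatible with tensor products, whose graded piece of weight $-2n$ is a sum of copies of $\Q_\ell(n)$. One has
\begin{equation}\label{ext}
\Ext^1_{\MT(N)}(\Q(0),\Q(n))=
\begin{cases}
\Z[1/N]^\times\otimes\Q& n=1,\\
K_{2n-1}(\Q)\otimes\Q& n\ge2,\\
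0& n\le0,
\end{cases}
\end{equation}
and the groups $\Ext^2$ vanish. The realization of the extension attached to a prime $p\mid N$ is given by the Kummer cocycle of $p$. In particular it is ramified at $p$.

Let $\cG_N$ be the proalgebraic group over $\Q_\ell$ of tensor automorphisms of the functor $V\mapsto V_\ell$. Its action on $\Q_\ell(1)$ gives an exact sequence
\[ 1\to U_N\to\cG_N\to\Gm\to1, \]
with $U_N$ prounipotent. A section $t:\Gm\to\cG_N$ grades the Lie algebra $\fu_N$ of $U_N$. For this grading $\fu_N$ is the completion of a free graded Lie algebra, and the part of degree $n$ of $\fu_N^\ab$ is dual to the group \eqref{ext} tensored with $\Q_\ell$. Any homogeneous lift of a basis of $\fu_N^\ab$ is a system of free generators, and there are finitely many generators in each degree.

The Galois action on realizations is a continuous homomorphism $G_\Q\to\cG_N(\Q_\ell)$ lifting $\chi$, unramified outside $N\ell$. A compact unipotent $\ell$-adic group is pro-$\ell$, so the image of $\Gal(\Qb/\Q(\mu_\ell))$ is pro-$\ell$. We obtain a homomorphism
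\[ \rho_N:G_N\to\cG_N(\Q_\ell), \]
and the equality $\Omega_N^\mt=\Omega_N$ says that $\rho_N$ is injective.

\subsection{Splitting by Frobenius}\label{s2.2}
The following use of Frobenius to split the weight filtration is standard.

\begin{lemma}\label{L1}
Let $p\ne\ell$ be a prime, and let $\vp\in G_N$ satisfy $\chi(\vp)=p$. There is a unique section $t:\Gm\to\cG_N$ with $t(p)=\rho_N(\vp)$. Define a continuous map $u:G_N\to U_N(\Q_\ell)$ by
\begin{equation}\label{defu}
\rho_N(g)=u(g)\,t(\chi(g)).
\end{equation}
Then $u(g)=u(g')$ if and only if $\rho_N(g^{-1}g')$ commutes with $\rho_N(\vp)$.
\end{lemma}

\begin{proof}
The element $\vp$ acts by the scalar $p^n$ on the graded piece of weight $-2n$ of $V_\ell$. These scalars are distinct, so $V_\ell$ is the direct sum of the eigenspaces of $\vp$. This decomposition is functorial and compatible with tensor products. Letting $t(x)$ act by $x^n$ on the $p^n$-eigenspace defines the section. It is unique because $p^\Z$ is Zariski dense in $\Gm$.

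Conjugation by $t(p)$ multiplies the part of degree $n\ge1$ of $\fu_N$ by $p^n$. Hence the centralizer of $t(p)$ in $\cG_N(\Q_\ell)$ is $t(\Q_\ell^\times)$, which gives the last assertion.
\end{proof}

\subsection{Matrix coefficients}\label{s2.3}
We use Kaplansky's form of the Stone--Weierstrass theorem \cite{Kap}. If $X$ is a profinite set and $E/\Q_\ell$ is finite, then an $E$-subalgebra of $C(X,E)$ which contains $1$ and separates points is dense for the supremum norm.

\begin{proposition}\label{P1}
Assume that $\rho_N$ is injective.

\emph{(i)} The matrix coefficients over $E$ of objects of $\MT(N)$ are dense in $C(G_N,E)$.

\emph{(ii)} Every finite $G_N$-module $B$ of $\ell$-power order is a subquotient of a stable lattice in $V_\ell$, for some object $V$ of $\MT(N)$.
\end{proposition}

\begin{proof}
(i) Direct sums and tensor products show that the matrix coefficients form a subalgebra containing $1$. It separates points because $\rho_N$ is injective.

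(ii) Let $\ell^n$ kill $B$, and let $\theta_1,\dots,\theta_r$ generate $\mathrm{Hom}(B,\Z/\ell^n\Z)$. The functions $g\mapsto\theta_i(gb)$ embed $B$ in $C(G_N,\Z/\ell^n\Z)^r$, on which $G_N$ acts by right translation. By (i), each of these finitely many functions is the reduction of a $\Z_\ell$-valued matrix coefficient. After taking a direct sum, we may assume that they all come from one motive $V$.

Let $W$ be the span of the matrix coefficients of $V$, and let $W^0\subset W$ be the stable lattice of $\Z_\ell$-valued functions. Then $B$ embeds in $(W^0/\ell^nW^0)^r$. The representation $W$ is a quotient of $V_\ell^d$, with $d=\dim V_\ell$, and $W^0$ is contained in the image of a stable lattice of $V_\ell^d$. Hence $B$ is a subquotient of a stable lattice in $V_\ell^{dr}$.
\end{proof}

\subsection{A freeness criterion}\label{s2.4}
Let $\cA=\Q_\ell\langle\!\langle \nu,e_1,e_2,\dots\rangle\!\rangle$ be a ring of power series in noncommuting variables of positive degrees, with finitely many variables in each degree. We give it the topology of coefficientwise convergence. An element is \emph{group-like} if it is the exponential of a Lie series. For $z\in\cA$, let $\bar z$ be the series in the $e_i$ obtained by setting $\nu=0$.

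For a profinite set $X$, let $\Phi(X)$ be the free pro-$\ell$ group on $X$. It is the inverse limit of the free pro-$\ell$ groups on the finite quotients of $X$. A continuous map from $X$ to a pro-$\ell$ group extends uniquely to a continuous homomorphism on $\Phi(X)$. The next proposition is a variant of the classical leading term argument of Magnus.

\begin{proposition}\label{P2}
Let $u:X\to\cA$ be a continuous map with group-like values, and assume that $x\mapsto\bar u(x)$ is injective. Then the map
\[ x\mapsto\exp\big(u(x)\,\nu\,u(x)^{-1}\big) \]
extends to an injective continuous homomorphism $\Phi(X)\to\cA^\times$.
\end{proposition}

\begin{proof}
Let $\Z_\ell[[X^k]]$ be the compact module of $\Z_\ell$-valued measures on $X^k$. The product of measures makes $\Lambda=\prod_{k\ge0}\Z_\ell[[X^k]]$ into a ring. The Magnus map $x\mapsto1+\delta_x$, with $\delta_x$ the Dirac measure, embeds $\Phi(X)$ in $\Lambda^\times$. For finite $X$ this is \cite[I, \S1.5]{Se}, and the general case follows by passing to the inverse limit.

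Put $y(x)=\exp(u(x)\nu u(x)^{-1})-1$, and define $I:\Lambda\to\cA$ by
\[ I\big((\mu_k)_k\big)=\sum_{k\ge0}\int_{X^k}y(x_1)\cdots y(x_k)\,d\mu_k. \]
Every word in the $k$-th term contains $\nu$ at least $k$ times. So each coefficient of this series is a finite sum of integrals of continuous functions. It follows that $I$ is a continuous ring homomorphism. As $I(1+\delta_x)=1+y(x)$, its restriction to $\Phi(X)$ is the required extension.

Let $w\in\Phi(X)$ with $w\ne1$, and write its image in $\Lambda$ as $1+\mu_k+\mu_{k+1}+\cdots$ with $k\ge1$ and $\mu_k\ne0$. Suppose that $I(w)=1$. The words containing $\nu$ exactly $k$ times give
\begin{equation}\label{lead}
\int_{X^k}z_0\,\nu\,z_1\,\nu\cdots\nu\,z_k\;d\mu_k=0,
\end{equation}
where
\[ z_0=\bar u(x_1),\qquad z_i=\bar u(x_i)^{-1}\bar u(x_{i+1})\quad(0<i<k),\qquad z_k=\bar u(x_k)^{-1}. \]
For a word $m$ in the $e_i$, let $c_m(z)$ be the coefficient of $m$ in $z$. Taking the coefficient of $m_0\nu m_1\cdots\nu m_k$ in \eqref{lead}, we see that $\mu_k$ annihilates all the functions
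\[ c_{m_0}(z_0)\,c_{m_1}(z_1)\cdots c_{m_k}(z_k). \]
The $z_i$ are group-like, so by the shuffle relations the span of these functions is a subalgebra of $C(X^k,\Q_\ell)$ containing $1$. It separates points, since the $z_i$ determine the $\bar u(x_i)$ and hence the $x_i$. It is therefore dense. This forces $\mu_k=0$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{S3}

In this section we assume Theorem~\ref{T3}, whose proof is independent of it.

\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose first that $\ell$ is regular. By \cite[Thm.~1.1]{Sh} and \cite{Br}, the kernel of the outer action of $G_\Q$ on the pro-$\ell$ fundamental group of $\PP^1_{\Qb}-\{0,1,\infty\}$ has fixed field $\Omega_1$. Take the standard tangential base point at $0$. This fundamental group is free pro-$\ell$, so it embeds in its unipotent completion over $\Q_\ell$. The latter is the realization of a pro-object of $\MT(1)$ \cite[\S\S4--5]{DG}. Hence the kernel of $\rho_1$ acts trivially on the fundamental group, and $\rho_1$ is injective.

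Now let $\ell$ be any odd prime for which $\rho_1$ is injective. Removing the factors $\ell$ from $N$ does not change $\Omega_N$ and can only shrink $\Omega_N^\mt$. By induction it is therefore enough to show the following: if $N=Mp$ with $p\nmid M\ell$ prime and $\rho_M$ is injective, then $\rho_N$ is injective.

Let $R=\Gal(\Omega_N/\Omega_M)$. As $\rho_M$ is injective, the kernel of $\rho_N$ is contained in $R$. We show that $\rho_N$ is injective on $R$ in three steps.

Fix a prime of $\Omega_N$ above $p$. Its inertia group is pro-$\ell$, hence tame and procyclic. Let $\tau$ be a topological generator of it, and let $\vp\in G_N$ be a lift of Frobenius, so that
\begin{equation}\label{tame}
\vp\tau\vp^{-1}=\tau^p,\qquad\chi(\vp)=p.
\end{equation}
Let $D\subset G_M$ be the closed subgroup generated by the image of $\vp$. The profinite set $X=G_M/D$ is the set of primes of $\Omega_M$ above $p$.

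\smallskip
$\bullet$ \emph{Generators of $R$.} Choose a continuous section $s:X\to G_N$ of the projection \cite[I, \S1.2]{Se}, and put
\[ \tau_x=s(x)\,\tau^{1/\chi(s(x))}\,s(x)^{-1}\in R. \]
This element generates the inertia group of a prime of $\Omega_N$ above $x$. By the maximality of $\Omega_M$, the group $R$ is topologically generated by the inertia groups above $p$, that is, by the $R$-conjugates of the $\tau_x$. Since $R$ is pro-$\ell$, passing to its Frattini quotient shows that the $\tau_x$ themselves generate it. Thus $x\mapsto\tau_x$ extends to a surjection
\begin{equation}\label{surj}
\Phi(X)\twoheadrightarrow R.
\end{equation}

\smallskip
$\bullet$ \emph{Their images.} Let $t$ and $u$ be attached to $\vp$ by Lemma~\ref{L1}, and put $\nu=\log\rho_N(\tau)\in\fu_N$. By \eqref{tame}, the element $\nu$ is homogeneous of degree one for the grading defined by $t$. It maps to $0$ in $\fu_M$, because $\rho_M$ is unramified at $p$. Its image in $\fu_N^\ab$ is nonzero, because $\tau$ acts nontrivially on the Kummer extension attached to $p$.

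By \eqref{ext}, the map $\fu_N^\ab\to\fu_M^\ab$ is surjective with one-dimensional kernel, so this kernel is spanned by $\nu$. Choose homogeneous elements $e_i\in\fu_N$ lifting a basis of $\fu_M^\ab$. Then $\nu$ and the $e_i$ freely generate $\fu_N$, and the images of the $e_i$ freely generate $\fu_M$. In this way $U_N(\Q_\ell)$ becomes the group of group-like elements in the ring $\cA$ of \S\ref{s2.4}, and the projection $U_N\to U_M$ becomes $z\mapsto\bar z$. As $\nu$ has degree one, \eqref{defu} gives
\begin{equation}\label{im}
\rho_N(\tau_x)=\exp\big(u(s(x))\,\nu\,u(s(x))^{-1}\big).
\end{equation}

\smallskip
$\bullet$ \emph{Independence.} The map $\bar u$ factors through $G_M$, where it is the map attached by Lemma~\ref{L1} to the image of $\vp$. Suppose that $\bar u(s(x))=\bar u(s(x'))$. By that lemma and the injectivity of $\rho_M$, the images in $G_M$ of $s(x)^{-1}s(x')$ and $\vp$ commute. By Theorem~\ref{T3}(ii), applied at level $M$, the first of these lies in $D$. Hence $x=x'$.

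Proposition~\ref{P2} now applies to the map $u\circ s$. Together with \eqref{im}, it shows that the composite of \eqref{surj} with $\rho_N$ is injective. Since \eqref{surj} is surjective, $\rho_N$ is injective on $R$.
\end{proof}

\begin{remark}
The proof also shows that \eqref{surj} is an isomorphism. This is an instance of the arithmetic Riemann existence theorem of Neukirch and Wingberg \cite[Ch.~X, \S5]{NSW}. The additional information here is that the free group remains free in the motivic Galois group.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\bar\rho$ be the semisimplified reduction of $\rho_f$ modulo $\lambda$, and let $\omega$ be the reduction of $\chi$.

Assume (i). As $\ell>2$, the Chebotarev and Brauer--Nesbitt theorems give $\bar\rho=\omega^i\oplus\omega^j$. Hence $\Gal(\Qb/\Q(\mu_\ell))$ acts on $T_f$ through a pro-$\ell$ group. Since $\rho_f$ is unramified outside $N\ell$, it factors through $G_N$. By Theorem~\ref{T2} we may apply Proposition~\ref{P1}. Its first part, applied to the function $\Tr\rho_f$, gives (ii). Its second part, applied to $T_f/\ell^nT_f$, gives (iii).

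Conversely, assume (ii) or (iii) for $n=1$. Then $\Tr\bar\rho$ takes the constant value $2$ on $Z=\Gal(\Qb/\Omega_N)$; in case (ii) this follows from the density of Frobenius elements. The identity $2\det h=(\Tr h)^2-\Tr h^2$ shows that $\bar\rho(Z)$ consists of unipotent elements. A normal $\ell$-subgroup acts trivially on a semisimple representation in characteristic $\ell$. So $\bar\rho$ factors through $G_N$, and then for the same reason through $\Gal(\Q(\mu_\ell)/\Q)$. It is therefore a sum of two powers of $\omega$, which is (i).
\end{proof}

\begin{corollary}\label{C1}
Let $\ell$ be an odd regular prime. The action of $G_\Q$ on the pro-$\ell$ fundamental groupoid of $\PP^1_{\Qb}-\{0,\pm1,\infty\}$, with the standard tangential base points at the punctures, cuts out the maximal pro-$\ell$ extension of $\Q(\mu_\ell)$ unramified outside $2\ell$.
\end{corollary}

\begin{proof}
The pro-$\ell$ groupoid embeds with Zariski dense image in its unipotent completion, so the two Galois actions have the same kernel. By a theorem of Deligne \cite{De}, the motivic unipotent fundamental groupoid of this curve generates the Tannakian category $\MT(2)$. The field in question is therefore $\Omega_2^\mt$, which equals $\Omega_2$.
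\end{proof}

\section{Centralizers of Frobenius elements}\label{S4}

We now prove Theorem~\ref{T3}. Let $n=\ell^m$ with $m\ge1$. Fix an integer $d>6$ which is a proper multiple of the order of $p$ modulo $n$, and set $q=p^d$. Consider the surjective homomorphism
\[ \psi:\FF_q^\times\to\mu_n(\FF_q),\qquad\psi(x)=x^{(q-1)/n}. \]
As $n$ is odd, $\psi(-1)=1$.

\subsection{Counting colored configurations}\label{s4.1}
For $r\ge2$, let $C\subset\mathbb A^r$ be the complement of the hyperplanes $x_i=x_j$, over $\Z[1/\ell]$. Let $\beta:Y\to C$ be the finite \'etale cover given by
\[ y_{ij}^n=x_i-x_j\qquad(1\le i<j\le r). \]
It is a torsor under the group scheme $A=\prod_{i<j}\mu_n$.

\begin{lemma}\label{L2}
The action of $G_\Q$ on $H^i_c(Y_{\Qb},\Q_\ell)$ factors through $G_1$. Moreover, the choice of a prime of $\Qb$ above $p$ identifies this space with $H^i_c(Y_{\overline\FF_p},\Q_\ell)$, compatibly with the actions of Frobenius and of $A$.
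\end{lemma}

\begin{proof}
We have $C\simeq\mathbb A^1\times\Gm\times M_{0,r+1}$. By \cite{Kn}, the scheme $C$ is therefore the complement of a relative normal crossings divisor in a smooth proper scheme over $\Z[1/\ell]$. For such a scheme, over a base with generic point of characteristic zero, the higher direct images with compact support of a lisse sheaf are lisse \cite[4.7.1]{Ka}. Applied to $\beta_*\Q_\ell$, this gives the second assertion, and shows that the action is unramified outside $\ell$.

It remains to see that $H=\Gal(\Qb/\Q(\mu_n))$ acts through a pro-$\ell$ group. By excision and induction on the number of hyperplanes, the composition factors of $H^i_c(C_{\Qb},\FF_\ell)$ are Tate twists of $\FF_\ell$, so $H$ acts unipotently on these groups. Over $\Q(\mu_n)$ the cover $\beta$ is a torsor under a constant $\ell$-group, so $\beta_*\FF_\ell$ is a successive extension of constant sheaves. Hence $H$ acts unipotently on $H^i_c(Y_{\Qb},\FF_\ell)$. This space contains the reduction modulo $\ell$ of the finitely generated module $H^i_c(Y_{\Qb},\Z_\ell)$, on which $H$ therefore acts through a pro-$\ell$ group.
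\end{proof}

\begin{proposition}\label{P3}
Let $g\in G_N$ commute with a Frobenius element $\vp$ at $p\nmid N\ell$, and let $a$ be the class of $\chi(g)$ modulo $n$. There is a permutation $\pi$ of $\FF_q$ such that
\begin{equation}\label{perm}
\psi\big(\pi(x)-\pi(y)\big)=\psi(x-y)^a\qquad\text{for all }x\ne y.
\end{equation}
\end{proposition}

\begin{proof}
Choose a prime of $\Qb$ above $p$ giving rise to $\vp$, and use it to identify $A(\Qb)$ with $A(\FF_q)$. For $\zeta=(\zeta_{ij})$ in this group, put
\[ P(\zeta)=\#\{x\in C(\FF_q):\ \psi(x_i-x_j)=\zeta_{ij}\text{ for all }i<j\}. \]
Let $F$ be the $q$-power Frobenius endomorphism of $Y_{\overline\FF_p}$. A point of $Y$ is fixed by $\zeta^{-1}F$ exactly when its coordinates satisfy $x_i\in\FF_q$ and $y_{ij}^{q-1}=\zeta_{ij}$. So there are $|A|\,P(\zeta)$ fixed points. The map $\zeta^{-1}F$ is the Frobenius endomorphism of a twist of $Y$. The Lefschetz trace formula and Lemma~\ref{L2} give
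\begin{equation}\label{lef}
|A|\,P(\zeta)=\sum_i(-1)^i\Tr\big(\zeta\,\vp^{-d}\ \big|\ H^i_c(Y_{\Qb},\Q_\ell)\big),
\end{equation}
where $\zeta$ acts on cohomology by pullback along $\zeta^{-1}$.

The action of $A$ on $Y$ is defined over $\Q$, so $g\zeta g^{-1}=\zeta^a$ as operators on cohomology. Since $g$ commutes with $\vp$, the operators $\zeta\vp^{-d}$ and $\zeta^a\vp^{-d}$ are conjugate. By \eqref{lef} we obtain $P(\zeta^a)=P(\zeta)$.

Now take $r=q$. Let $x_1,\dots,x_q$ be an enumeration of $\FF_q$, and put $\zeta_{ij}=\psi(x_i-x_j)$. Then $P(\zeta^a)=P(\zeta)>0$. Hence there are distinct $x'_1,\dots,x'_q\in\FF_q$ with $\psi(x'_i-x'_j)=\zeta_{ij}^a$ for $i<j$. Since $\psi(-1)=1$, the permutation $\pi(x_i)=x'_i$ satisfies \eqref{perm}.
\end{proof}

\subsection{Permutations of a finite field}\label{s4.2}
We use the following theorem of McConnel \cite{Mc}, proved by Carlitz \cite{Ca} for the quadratic character. If $\psi$ is a nontrivial character of $\FF_q^\times$, then a permutation $\gamma$ of $\FF_q$ satisfying
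\begin{equation}\label{mcc}
\psi\big(\gamma(x)-\gamma(y)\big)=\psi(x-y)\qquad\text{for all }x\ne y
\end{equation}
has the form $\gamma(x)=bx^{p^j}+c$. Permutations which are allowed to permute the values of $\psi$ were described by Lenstra \cite{Le}. We derive from McConnel's theorem the case that we need.

\begin{lemma}\label{L3}
If a permutation $\pi$ of $\FF_q$ satisfies \eqref{perm} with $a\in(\Z/n\Z)^\times$, then $a$ is a power of $p$ modulo $n$.
\end{lemma}

\begin{proof}
After composing with a translation we may assume $\pi(0)=0$. Let $\Gamma$ be the group of permutations satisfying \eqref{mcc}; it is normalized by $\pi$. By McConnel's theorem $\Gamma=T\rtimes\Gamma_0$, where $T$ is the group of translations and the stabilizer $\Gamma_0$ of $0$ satisfies
\[ \Ker\psi\subset\Gamma_0\subset\FF_q^\times\rtimes\Gal(\FF_q/\FF_p). \]

Since $d>6$, Zsigmondy's theorem provides a prime $s$ modulo which $p$ has order exactly $d$. We have $s\nmid d$, because $s\equiv1\pmod d$. We also have $s\ne\ell$, because the order of $p$ modulo $\ell$ is less than $d$. Therefore the Sylow $s$-subgroup $S$ of $\FF_q^\times$ lies in $\Ker\psi$, and it is the unique Sylow $s$-subgroup of $\Gamma_0$. It lies in no proper subfield, so $\FF_p[S]=\FF_q$.

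A normal $p$-subgroup of $\Gamma_0$ commutes with $S$. It thus acts $\FF_q$-linearly, and so it is trivial. It follows that $T$ is the largest normal $p$-subgroup of $\Gamma$. Hence $\pi$ normalizes $T$, which means that $\pi$ is additive.

The permutation $\pi$ also normalizes $\Gamma_0$, hence $S$, and hence the ring $\FF_p[S]=\FF_q$ acting by multiplication. So $\pi$ is semilinear: $\pi(x)=bx^{p^j}$ for some $b$ and $j$. Now \eqref{perm} reads $\psi(b)\psi(z)^{p^j}=\psi(z)^a$ for all $z\ne0$. Taking $z=1$ gives $\psi(b)=1$, and the surjectivity of $\psi$ gives $a\equiv p^j\pmod n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
(i) By Proposition~\ref{P3} and Lemma~\ref{L3}, the unit $\chi(g)$ is congruent to a power of $p$ modulo $\ell^m$ for every $m$.

(ii) Let $D$ be the closed subgroup generated by $\vp$, and let $g$ commute with $\vp$. By (i) there is $h\in D$ with $\chi(h)=\chi(g)$. By Lemma~\ref{L1} we have $u(g)=u(h)$, so $\rho_N(g)=\rho_N(h)$. As $\rho_N$ is injective, $g=h$.
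\end{proof}

\section{Examples}\label{S5}

Part (i) of Theorem~\ref{T3} has content only when $p$ does not generate a dense subgroup of $\Z_\ell^\times$. For a congruence of local origin, with $\ell\mid p^k-1$ and $\ell>k+1$, this is always the case. All the primes $\ell$ below are regular.

\begin{example}
The newform $q-10q^2-14q^3+\cdots$ of weight $6$ and level $7$ satisfies $a_v\equiv1+v^5\pmod{43}$ for $v\ne7$ \cite[\S5]{GP}. By Theorem~\ref{T1}, its $43$-adic representation comes from mixed Tate motives over $\Z[1/7]$ modulo every power of $43$.

There are seven primes above $7$ in $\Q(\mu_{43^\infty})$. As $7^3\equiv-1\pmod{43}$, the Jacobi sums of $43$-power order at these primes are rational numbers, and they do not tell the primes apart. These sums correspond to $r=3$ in \S\ref{s4.1}, so larger configurations are really needed.
\end{example}

\begin{example}
The newform $q-2q^2-q^3+\cdots$ of weight $6$ and level $19$ satisfies a Ramanujan congruence modulo $7$ \cite[\S5]{GP}, so Theorem~\ref{T1} applies with $N=19$. Here $19^3+1=20\cdot7^3$, and $19$ is a $49$-th power in $\Z_7^\times$. Nevertheless, by Theorem~\ref{T3}, a Frobenius element at $19$ is not even a seventh power in $G_1$.
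\end{example}

\begin{example}
The elliptic curve $X_0(11)$ has a rational point of order $5$. Hence for every $n$ its $5^n$-torsion is a subquotient of a lattice in the $5$-adic realization of a mixed Tate motive over $\Z[1/11]$. By Theorem~\ref{T2}, such motives also cut out the cyclic quintic field $\Q(\mu_{11})^+$.
\end{example}

\begin{example}
The newform $\eta(z)^8\eta(2z)^8=q-8q^2+12q^3+\cdots$ of weight $8$ and level $2$ satisfies $a_v\equiv1+v^7$ modulo $17=2^4+1$ for odd $v$. By Corollary~\ref{C1}, its $17$-adic representation factors through the Galois action on the pro-$17$ fundamental groupoid of $\PP^1-\{0,\pm1,\infty\}$.
\end{example}

\end{document}
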